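\documentclass{amsart}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\makeatletter
\@addtoreset{claim}{theorem}
\makeatother
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\W}{\mathcal{W}}

\begin{document}
\title[Closed ideals]{Closed ideals of Lie algebras of Volterra operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 47L70, 17B65; Secondary 47A15, 47B07, 46B10}
\keywords{Volterra Operator, Topologically Simple Lie Algebra, Subgraded Lie
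Algebra, Graded Ampliation, Minimal Vector, Reflexive Space.}

\begin{abstract}
We solve the problem, posed by Wojty\'{n}ski in 1977, of whether every closed
Lie algebra of compact quasinilpotent operators, of dimension greater than
one, has a nontrivial closed ideal. The answer is affirmative on every
reflexive Banach space, in particular on Hilbert space. It is negative in
general: iterating graded ampliations, we construct topologically simple
algebras of this kind on $\ell^{1}$ and on $c_{0}$. As a consequence, among
spaces with an unconditional basis the affirmative answer characterizes
reflexivity.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Aim of the paper and history of the problem}

Engel's theorem gives two kinds of information about a Lie algebra of
nilpotent matrices. The algebra has invariant subspaces, and it has ideals.
When nilpotent matrices are replaced by compact quasinilpotent
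(\textit{Volterra}) operators on a Banach space, these two conclusions become
separate problems.

For associative algebras both were solved in the 1970s, the first by Lomonosov
\cite{Lom} and the second by Wojty\'{n}ski \cite{Woj78}. For Lie algebras the
first was solved by Shulman and Turovskii \cite{ShT2000}, whose theorem was
extended to subgraded Lie algebras, Lie triple systems and Jordan algebras by
Kennedy, Shulman and Turovskii \cite{KST}. The second is the subject of the
present paper. It was raised by Wojty\'{n}ski \cite[Question 3]{Woj}:
\textit{must a closed Lie algebra of Volterra operators on a Banach space have
a nontrivial closed ideal?} Algebras of dimension at most one are of course
excluded.

\begin{definition}
A Banach Lie algebra $L$ is called topologically simple if $\dim L>1$ and the
only closed ideals of $L$ are $0$ and $L$.
\end{definition}

A closed ideal is an invariant subspace for the operators
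$\ad a:x\mapsto[a,x]$. In the associative case one can work with the operators
$x\mapsto axb$, which are compact, and apply Lomonosov's technique. Banach Lie
algebras with compact adjoint action are accessible for a similar reason (see
\cite{ShT2000, ShT2005}). But the compactness of $a$ does not make $\ad a$
compact, and quasinilpotence alone does not produce invariant subspaces, either
on $\ell^{1}$ \cite{Read} or on Hilbert space (see \cite{Bad} and the
references there).

The closest earlier work is that of Bre\v{s}ar, Shulman and Turovskii
\cite{BST}. They proved that an infinite dimensional closed Lie algebra of
compact operators is never simple in the algebraic sense, and answered
Wojty\'{n}ski's question under various additional hypotheses. Patnaik
\cite{Pat} studied algebraic simplicity for Lie algebras of compact operators
on Hilbert space. The recent survey \cite{Sar} still treats the question as
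open, also for Hilbert space.

We show that the answer depends on the underlying space. Our approach comes
from the following notions of \cite{KST}.

\begin{definition}
Let $\Gamma$ be an abelian group. A $\Gamma$-subgrading of a Lie algebra $M$
is a family of subspaces $M_{\gamma}$, $\gamma\in\Gamma$, which span $M$ and
satisfy $[M_{\gamma},M_{\delta}]\subset M_{\gamma+\delta}$. Its graded
ampliation is the Lie subalgebra
$\bigoplus_{\gamma}M_{\gamma}\otimes t^{\gamma}$ of
$M\otimes\mathbb{C}[\Gamma]$, where $(t^{\gamma})$ is the standard basis of
the group algebra.
\end{definition}

In \cite[Section 5]{KST} the ampliation is formed for a finite group, by means
of a finite dimensional representation. The point of a subgrading is that its
components may overlap. The ampliation separates them, and the homomorphism
$x\otimes t^{\gamma}\mapsto x$ merges them again. We use overlapping
components both to produce ideals and to destroy them.

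\subsection{Organization of the paper and summary of results}

The paper has two parts, whose main theorems are proved independently.

\subsubsection{Lie algebras with weakly compact adjoint action}

The main result of Part \ref{part1} (Sections \ref{sprel}--\ref{sideals}) is
Theorem \ref{main1}. It states that a closed Lie algebra $L$ of Volterra
operators is not topologically simple if $\ad a$ is weakly compact on $L$ for
at least one non-zero $a\in L$. This hypothesis is automatic on a reflexive
space, so \textit{Wojty\'{n}ski's question has an affirmative answer on every
reflexive space} (Corollary \ref{reflexive}).

Section \ref{sprel} collects the known facts that we need. In Section
\ref{sminimal} we adapt the method of minimal vectors of Ansari and Enflo
\cite{AE}, in the Banach space form due to Troitsky \cite{Tro}, to the adjoint
representation. This yields an ideal in the algebra of bounded sequences in
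$L$. To return to $L$, we observe in Section \ref{sideals} that constant
sequences and certain weakly null sequences behave like the even and the odd
component of a $\mathbb{Z}_{2}$-grading. Modulo the ideal the two components
overlap, and their intersection is an ideal, as in the proof of
\cite[Lemma 9.1]{KST}. A closed ideal of $L$ is obtained from this
intersection.

\subsubsection{A topologically simple Lie algebra of Volterra operators}

The main result of Part \ref{part2} (Sections \ref{sext}--\ref{scons}) is
Theorem \ref{main2}: \textit{there is a topologically simple closed Lie algebra
of Volterra operators on $\ell^{1}$}.

In Section \ref{sext} we describe two ways to enlarge a finite dimensional
graded nilpotent Lie algebra. The first is a graded ampliation, which gives
each element a copy of positive degree. The second is a variant of the wreath
product of Lie algebras (see \cite{Shm}), which places these copies in the
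ideal generated by a prescribed element. In Section \ref{srep} we alternate the
two operations and represent the limit on $\ell^{1}$, with a norm in which the
copies are close to the originals. Simplicity is proved in Section
\ref{ssimple}. The general plan of choosing a norm inductively so that every
non-zero vector becomes cyclic goes back to Enflo \cite{Enf} and Read (see
\cite{Read}).

In Section \ref{scons} we combine the two theorems. A space with an
unconditional basis carries a topologically simple closed Lie algebra of
Volterra operators if and only if it is not reflexive (Corollary
\ref{uncond}). On a reflexive space, every topologically simple closed Lie
algebra of compact operators is the closure of its finite rank operators
(Corollary \ref{finrank}).

\part{\label{part1}Lie Algebras with Weakly Compact Adjoint Action}

Here we prove the affirmative half of the solution, Theorem \ref{main1}. It
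applies to every closed Lie algebra of Volterra operators on a reflexive space.

\section{\label{sprel}Preliminaries}

All spaces are complex. We write $\mathcal{B}(\X)$ and $\mathcal{K}(\X)$ for
the bounded and the compact operators on a Banach space $\X$. A Lie algebra of
operators is \textit{closed} if it is closed in the operator norm, and
\textit{Volterra} if it consists of Volterra operators. Since the spectral
radius is continuous on $\mathcal{K}(\X)$, a norm limit of Volterra operators
is Volterra. A topologically simple Lie algebra is not commutative, so its
center is zero.

\begin{theorem}
\cite{ShT2000}\label{triang} For every Volterra Lie algebra $L$ on $\X$ there
is a maximal chain of closed subspaces of $\X$ whose members are invariant
under $L$.
\end{theorem}

A maximal chain contains $0$ and $\X$ and is closed under intersections and
closed linear spans. Each of its gaps is one-dimensional.

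Let $\mathrm{L}_{a}x=ax$ and $\mathrm{R}_{a}x=xa$.

\begin{theorem}
\cite{Val}\label{vala} If $a,b\in\mathcal{K}(\X)$, then
$\mathrm{L}_{a}\mathrm{R}_{b}$ is a compact operator on $\mathcal{B}(\X)$. In
particular, $\Vert ax_{n}b\Vert\rightarrow0$ for every weakly null sequence
$(x_{n})$ in the Banach space $\mathcal{B}(\X)$.
\end{theorem}

The next fact is also known; the argument is taken from \cite{Kal}.

\begin{lemma}
\label{weak} Let $L$ be a closed Lie algebra of compact operators on a
reflexive space $\X$. Then $\ad a$ is weakly compact on $L$ for every $a\in L$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the product of the closed unit balls of $\X$ and $\X^{\ast}$,
with their weak topologies. Assigning to $x\in\mathcal{K}(\X)$ the function
$(\xi,f)\mapsto f(x\xi)$, we embed $\mathcal{K}(\X)$ isometrically in
$C(\Omega)$. The unit ball of $\mathcal{B}(\X)$ is compact in the weak operator
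topology. Hence its image under $x\mapsto[a,x]$ is a bounded subset of
$C(\Omega)$ which is compact for pointwise convergence. By Grothendieck's
theorem \cite{Gro}, such a set is weakly compact. It remains to note that $L$
is weakly closed.
\end{proof}

For a bounded set $M$ of operators, $\Vert M\Vert$ is the supremum of the norms
of its elements, $M^{n}$ is the set of products of $n$ of its elements, and
\[
\rho(M)=\lim\Vert M^{n}\Vert^{1/n}
\]
is its \textit{joint spectral radius}. If $\Y\subset\Z$ are closed invariant
subspaces, $M|(\Z/\Y)$ denotes the set of induced operators. We recall the
proof of a standard estimate (see \cite{ShT2000}).

\begin{lemma}
\label{gaps} If $0=\X_{0}\subset\dots\subset\X_{r}=\X$ are closed subspaces
invariant under a bounded set $M$, then
$\rho(M)\leq\max_{i}\rho(M|(\X_{i}/\X_{i-1}))$.
\end{lemma}

\begin{proof}
By induction it suffices to treat a chain $0\subset\Y\subset\X$. Let
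$b,c\in M^{n}$. For a unit vector $\xi$, split $c\xi$ into an almost nearest
point of $\Y$ and a remainder. This gives
\[
\Vert bc\Vert\leq2\Vert b|\Y\Vert\,\Vert c\Vert+\Vert b\Vert\,\Vert
c|(\X/\Y)\Vert.
\]
Taking suprema and $n$-th roots, we obtain
$\rho(M)^{2}\leq\rho(M)\max\{\rho(M|\Y),\rho(M|(\X/\Y))\}$.
\end{proof}

\section{\label{sminimal}Minimal Vectors for the Adjoint Representation}

In this section $L$ is a closed Volterra Lie algebra on $\X$. Let $S$ be the
semigroup of operators on $L$ generated by the identity and all $\ad x$ with
$x\in L$ and $\Vert x\Vert\leq1/2$. It consists of contractions, and a linear
subspace of $L$ is an ideal exactly when it is invariant under $S$.

The usual method of minimal vectors concerns operators commuting with a
quasinilpotent operator. The following lemma replaces commutativity.

\begin{lemma}
\label{uniform} $\rho(S\ad a)=0$ for every $a\in L$.
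\end{lemma}

\begin{proof}
Let $\mathfrak{N}$ be a chain as in Theorem \ref{triang}. We begin with a
compactness argument going back to Ringrose \cite{Rin}.

\begin{claim}
\label{ringrose} For every $\varepsilon>0$ there is a finite chain
$0=\X_{0}\subset\dots\subset\X_{r}=\X$ in $\mathfrak{N}$ such that
$\Vert a|(\X_{i}/\X_{i-1})\Vert\leq\varepsilon$ for all $i$.
\end{claim}

Let $\W\in\mathfrak{N}$. If $\W\neq\X$, there is $\W^{+}\supsetneq\W$ in
$\mathfrak{N}$ with $\Vert a|(\W^{+}/\W)\Vert\leq\varepsilon$. Indeed, if $\W$
has an immediate successor, then $a$ induces zero on the one-dimensional gap.
Otherwise $\W$ is the intersection of all larger $\Y\in\mathfrak{N}$. The
compact sets
\[
\overline{\{a\xi:\xi\in\Y,\ \Vert\xi\Vert\leq1\}}\cap
\{\zeta:\operatorname{dist}(\zeta,\W)\geq\varepsilon\}
\]
are then nested and have empty intersection, so one of them is empty.

If $\W\neq0$, there is $\W^{-}\subsetneq\W$ in $\mathfrak{N}$ with
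$\Vert a|(\W/\W^{-})\Vert\leq\varepsilon$. This is again clear if $\W$ has an
immediate predecessor. Otherwise the functions
$\operatorname{dist}(\cdot,\Y)$, for $\Y\subsetneq\W$, decrease to zero on
$\W$. The convergence is uniform on the precompact image of the unit ball of
$\W$ under $a$.

Put $0^{-}=0$ and $\X^{+}=\X$. The sets
$\{\W\}\cup\{\Y\in\mathfrak{N}:\W^{-}\subsetneq\Y\subsetneq\W^{+}\}$ are open
in the order topology, in which the complete chain $\mathfrak{N}$ is compact.
Choose a finite subcover, and form the chain consisting of $0$, $\X$ and the
corresponding $\W^{-},\W,\W^{+}$. Any two consecutive members of this chain
lie between $\W^{-}$ and $\W$, or between $\W$ and $\W^{+}$, for some $\W$.
This proves the claim.

Let $B$ be the semigroup of all contractions on $\X$ which leave the members of
$\mathfrak{N}$ invariant. By Claim \ref{ringrose} and Lemma \ref{gaps},
\begin{equation}
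\rho(Ba)=\rho(aB)=0. \label{ba}
\end{equation}

\begin{claim}
\label{binomial} $\Vert(S\ad a)^{n}\Vert\leq\sum_{i=0}^{n}\binom{n}{i}
\Vert(Ba)^{i}\Vert\,\Vert(aB)^{n-i}\Vert$, where the zeroth power of a set is
$\{1\}$.
\end{claim}

Since $\ad x=\frac{1}{2}(\mathrm{L}_{2x}+\mathrm{R}_{-2x})$, every element of
$S$ is the restriction to $L$ of a convex combination of operators
$\mathrm{L}_{b}\mathrm{R}_{c}$ with $b,c\in B$. Expand a product of $n$
operators of the form
$\mathrm{L}_{b}\mathrm{R}_{c}(\mathrm{L}_{a}-\mathrm{R}_{a})$. A term in which
$\mathrm{L}_{a}$ is chosen $i$ times is a left multiplication by an element of
$(Ba)^{i}B$, composed with a right multiplication by an element of
$B(aB)^{n-i}$. The claim follows.

By (\ref{ba}), for each $\varepsilon>0$ there is $C$ such that
$\Vert(Ba)^{i}\Vert$ and $\Vert(aB)^{i}\Vert$ are at most $C\varepsilon^{i}$
for all $i$. Claim \ref{binomial} gives
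$\Vert(S\ad a)^{n}\Vert\leq C^{2}(2\varepsilon)^{n}$.
\end{proof}

\begin{lemma}
\label{minimal} Suppose that $L$ is topologically simple, and that $\ad a$ is
weakly compact on $L$ for some non-zero $a\in L$. Then there are $x_{0}\in L$,
a sequence $(x_{n})_{n\geq1}$ in $L$ converging weakly to a non-zero element
$x$, and functionals $f_{n}\in L^{\ast}$ of norm one, such that
\[
\inf_{n}|f_{n}(x_{0})|>0\quad\text{and}\quad
\lim_{n}\,\sup_{s\in S}|f_{n}(sx_{n})|=0.
\]
\end{lemma}

\begin{proof}
The operator $T=\ad a$ is non-zero. Choose a unit vector $x_{0}\in L$ and
$\varepsilon>0$ with $\varepsilon\Vert T\Vert<\Vert Tx_{0}\Vert$; then
$\varepsilon<1$. Let $G$ be the open ball in $L$ with center $x_{0}$ and radius
$\varepsilon$. Let $C_{0}$ be the unit ball of $L$, and let $C_{n+1}$ be the
absolutely convex hull of $STC_{n}$.

The span of $C_{n+1}$ is an ideal of $L$. If $\spn C_{n}$ is dense, this ideal
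is non-zero, and hence is dense too. Thus all the numbers
\[
\lambda_{n}=\inf\{\lambda>0:\lambda C_{n}\cap G\neq\emptyset\}
\]
are finite. They satisfy $\lambda_{n}\Vert(ST)^{n}\Vert\geq1-\varepsilon$. By
Lemma \ref{uniform}, $\lambda_{n}^{1/n}\rightarrow\infty$, whence
\begin{equation}
\liminf\lambda_{n}/\lambda_{n+1}=0. \label{ratio}
\end{equation}

Choose $z_{n}\in2\lambda_{n}C_{n}\cap G$. The absolutely convex set
$\frac{1}{2}\lambda_{n+1}C_{n+1}$ does not meet $G$, so there is a functional
$f_{n}$ of norm one with
\[
\tfrac{1}{2}\lambda_{n+1}\sup_{y\in C_{n+1}}|f_{n}(y)|\leq
\operatorname{Re}f_{n}(x_{0})-\varepsilon\leq1.
\]
In particular, $|f_{n}(x_{0})|\geq\varepsilon$. Put $x_{n}=Tz_{n}$ for
$n\geq1$. Since $Sx_{n}\subset2\lambda_{n}C_{n+1}$, we have
\[
\sup_{s\in S}|f_{n}(sx_{n})|\leq4\lambda_{n}/\lambda_{n+1}.
\]
By (\ref{ratio}) and the weak compactness of $T$, we can pass to a subsequence
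along which the right side tends to zero and $x_{n}$ converges weakly to some
$x\in L$. As $\Vert x-Tx_{0}\Vert\leq\varepsilon\Vert T\Vert<\Vert Tx_{0}\Vert$,
we have $x\neq0$.
\end{proof}

\section{\label{sideals}Existence of Closed Ideals}

Let $L$ be a closed Lie algebra of compact operators, and let
$\ell^{\infty}(L)$ be the Lie algebra of bounded sequences in $L$, with
termwise operations. We identify $L$ with the constant sequences, and put
\[
L_{\mathrm{odd}}=\spn\{([a,s_{n}])_{n}:a\in L,\ (s_{n})\text{ is weakly null
in }L\}.
\]
The elements of $L_{\mathrm{odd}}$ are weakly null, so
\[
\lbrack L,L_{\mathrm{odd}}]\subset L_{\mathrm{odd}}.
\]
Part (i) of the next lemma is a substitute for the remaining rule of a
$\mathbb{Z}_{2}$-grading, that the bracket of two odd elements is even.

\begin{lemma}
\label{odd} Let $p,q\in L_{\mathrm{odd}}$ and $c\in L$.

\begin{itemize}
\item[(i)] The sequence $([c,[p_{n},q_{n}]])$ is precompact in norm.

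\item[(ii)] There is a strictly increasing sequence of indices $m(n)$ such that
$\Vert[c,[p_{n},q_{m(n)}]]\Vert\rightarrow0$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose first that $p_{n}=[a,s_{n}]$ and $q_{m}=[b,t_{m}]$, where $(s_{n})$ and
$(t_{m})$ are weakly null. Then
\begin{align*}
cp_{n}q_{m} &  =-cas_{n}t_{m}b+c(as_{n}b)t_{m}-(cs_{n}a)q_{m},\\
p_{n}q_{m}c &  =-as_{n}t_{m}bc+s_{n}(at_{m}b)c+p_{n}(bt_{m}c).
\end{align*}
By Theorem \ref{vala}, the factors in parentheses tend to zero in norm.
Treating $q_{m}p_{n}$ in the same way, we obtain
\begin{equation}
\Vert\lbrack c,[p_{n},q_{m}]]-g_{n,m}\Vert\rightarrow0\quad\text{as }
\min(n,m)\rightarrow\infty, \label{gnm}
\end{equation}
where
\[
g_{n,m}=[c,\,bt_{m}s_{n}a-as_{n}t_{m}b].
\]
Again by Theorem \ref{vala}, the set of all $g_{n,m}$ is precompact, and
$\Vert g_{n,m}\Vert\rightarrow0$ as $m\rightarrow\infty$ for each fixed $n$.

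For general $p$ and $q$, bilinearity gives (\ref{gnm}) with a finite sum of
such families in the role of $g_{n,m}$, and this sum has the same two
properties. For (i) take $m=n$. For (ii) choose a strictly increasing $m(n)$
with $\Vert g_{n,m(n)}\Vert<1/n$.
\end{proof}

We can now prove the main result of this part.

\begin{theorem}
\label{main1} Let $L$ be a closed Volterra Lie algebra on a Banach space, with
$\dim L>1$. If $\ad a$ is weakly compact on $L$ for some non-zero $a\in L$,
then $L$ has a nontrivial closed ideal.
\end{theorem}

\begin{proof}
Assume that $L$ is topologically simple, and take $x_{0}$, $x_{n}$, $x$ and
$f_{n}$ from Lemma \ref{minimal}. Let
\[
J=\Big\{(y_{n})\in\ell^{\infty}(L):\lim_{n}\,\sup_{s\in S}|f_{n}(sy_{n})|=0\Big\}.
\]
This is a closed subspace containing $(x_{n})$ and all sequences that tend to
zero in norm. It is an ideal of $\ell^{\infty}(L)$, because $S\ad b\subset S$
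whenever $\Vert b\Vert\leq1/2$. We write $\equiv$ for congruence modulo $J$.
The closed ideal $J\cap L$ of $L$ does not contain $x_{0}$, so
\begin{equation}
J\cap L=0. \label{zero}
\end{equation}
All this remains true if the sequences $(x_{n})$ and $(f_{n})$ are replaced by
a common subsequence.

\begin{claim}
\label{overlap} $N:=L\cap(L_{\mathrm{odd}}+J)$ is dense in $L$.
\end{claim}

Clearly $N$ is an ideal of $L$. For every $b\in L$ we have
\[
\lbrack b,x]\equiv([b,x-x_{n}])_{n}\in L_{\mathrm{odd}},
\]
so $[L,x]\subset N$. Since the center of $L$ is zero, $N\neq0$, and the claim
follows.

Thus no non-zero element of $L$ commutes with $N$. We can therefore choose
$y_{1},y_{2},c,y_{3},d\in N$, one after another, so that
\[
z:=[c,[y_{2},y_{1}]]\neq0\quad\text{and}\quad w:=[d,[z,y_{3}]]\neq0.
\]
Take $p^{(i)}\in L_{\mathrm{odd}}$ with $p^{(i)}\equiv y_{i}$, and put
\[
q=[c,[y_{2},p^{(1)}]]\in L_{\mathrm{odd}},\qquad r=[d,[q,p^{(3)}]].
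\]
Then $q\equiv z$ and $r\equiv w$. By Lemma \ref{odd}(i), after passing to a
common subsequence of all the sequences involved, we may assume that $(r_{n})$
converges in norm. The congruences persist, so the limit is congruent to $w$.
By (\ref{zero}),
\[
\Vert r_{n}-w\Vert\rightarrow0.
\]

\begin{claim}
\label{inj} $w\in J$.
\end{claim}

By Lemma \ref{odd}(ii), there is a strictly increasing sequence $m(n)$ such
that $[c,[p_{n}^{(2)},p_{m(n)}^{(1)}]]\rightarrow0$. Since
$y_{2}\equiv p^{(2)}$ and $J$ is an ideal of the whole algebra
$\ell^{\infty}(L)$, we obtain
\[
(q_{m(n)})_{n}=([c,[y_{2},p_{m(n)}^{(1)}]])_{n}\equiv
([c,[p_{n}^{(2)},p_{m(n)}^{(1)}]])_{n}\equiv0.
\]
Hence the sequence $r_{m(n)}=[d,[q_{m(n)},p_{m(n)}^{(3)}]]$ also belongs to
$J$. It converges to $w$ in norm, so $w\in J$.

Since $w\neq0$, Claim \ref{inj} contradicts (\ref{zero}).
\end{proof}

\begin{corollary}
\label{reflexive} On a reflexive Banach space, every closed Volterra Lie
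algebra of dimension greater than one has a nontrivial closed ideal.
\end{corollary}

\begin{proof}
Combine Lemma \ref{weak} with Theorem \ref{main1}.
\end{proof}

Even on Hilbert space, the conclusion cannot be strengthened to the existence
of a maximal subspace chain in $L$ consisting of ideals.

\begin{example}
Let $T$ be a quasinilpotent operator without nontrivial closed invariant
subspaces on an infinite dimensional Hilbert space $\mathcal{H}$ (see
\cite[Corollary 1.1]{Bad}). Put
\[
r_{n}=\sup_{m\geq n}\Vert T^{m}\Vert^{1/m},\qquad\omega_{0}=1,\qquad
\omega_{n}=2^{n}r_{1}\cdots r_{n}.
\]
Then $\omega_{n}\geq2^{n}\Vert T^{n}\Vert>0$ and
$\omega_{n+1}/\omega_{n}\rightarrow0$. On $\ell^{2}\oplus\mathcal{H}^{\ast}$
define compact operators $a$ and $b_{z}$, for $z\in\mathcal{H}$, by
\[
a(\xi,f)=\big((\omega_{n+1}\xi_{n+1}/\omega_{n})_{n\geq0},\,0\big),\qquad
b_{z}(\xi,f)=\big((f(T^{n}z)/\omega_{n})_{n\geq0},\,0\big).
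\]
We have $\Vert z\Vert\leq\Vert b_{z}\Vert\leq2\Vert z\Vert$,
$b_{z}b_{z^{\prime}}=0$ and $[a,b_{z}]=b_{Tz}$. So the operators
$\lambda a+b_{z}$ form a closed Volterra Lie algebra, in which the $b_{z}$ form
a minimal closed ideal of codimension one. Every closed ideal of this algebra
therefore has dimension or codimension at most one.
\end{example}

\part{\label{part2}A Topologically Simple Lie Algebra of Volterra Operators}

We now show that the weak compactness hypothesis in Theorem \ref{main1} cannot
be dropped. The algebra is built first, from finite dimensional pieces, and the
norm is chosen afterwards. The outcome is Theorem \ref{main2}.

\section{\label{sext}Two Extensions of Graded Nilpotent Lie Algebras}

We order $\mathbb{Z}^{r}$ lexicographically: a vector is positive if its first
non-zero coordinate is positive. The relation $\geq$ is preserved by addition
and by truncation to the first $k$ coordinates.

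\begin{definition}
A frame of length $r\geq0$ is a finite dimensional Lie algebra $E=M\oplus H$,
where $M$ is a nilpotent ideal and $H$ is a commutative subalgebra, together
with distinguished elements $d_{1},\dots,d_{r}\in H$, such that the following
conditions hold.

\begin{itemize}
\item[(a)] $M$ is spanned by common eigenvectors of $\ad H$, called weight
vectors, and no non-zero element of $M$ commutes with $H$.

\item[(b)] For each weight vector, the eigenvalues $\alpha_{1},\dots,\alpha_{r}$
of $\ad d_{1},\dots,\ad d_{r}$ form a vector $\alpha\geq0$ in $\mathbb{Z}^{r}$.
\end{itemize}
\end{definition}

Direct sums here are sums of vector spaces. We say that $x\in M$ has
\textit{degree} $\alpha$ if $[d_{i},x]=\alpha_{i}x$ for all $i$. This defines a
$\mathbb{Z}^{r}$-grading of $M$. For $1\leq k\leq r$ and $m\geq1$, let
$F_{k,m}(M)$ be the span of the elements whose degrees satisfy
\[
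(\alpha_{1},\dots,\alpha_{k})\geq(0,\dots,0,m).
\]
By (b), it is an ideal of $E$. Put $I_{k}(M)=F_{k,1}(M)$ and $I_{0}(M)=0$. Thus
$I_{k}(M)$ is spanned by the elements with
$(\alpha_{1},\dots,\alpha_{k})\neq0$. Directly from the definitions,
\begin{equation}
(\ad d_{k}-m)F_{k,m}(M)\subset F_{k,m+1}(M),\qquad
\bigcap_{m\geq1}F_{k,m}(M)=I_{k-1}(M). \label{filt}
\end{equation}

\begin{definition}
An extension of a frame $E=M\oplus H$ of length $r$ is a frame
$E^{\prime}=M^{\prime}\oplus H^{\prime}$ of length at least $r$ which contains
$E$ as a subalgebra, together with decompositions
\[
M^{\prime}=M\oplus K,\qquad H^{\prime}=H\oplus D,
\]
such that $[E,K]\subset K$, $[E,D]=0$, and the projection
$P:M^{\prime}\rightarrow M$ along $K$ maps $F_{k,m}(M^{\prime})$ into
$F_{k,m}(M)$ for all $k\leq r$ and $m\geq1$.
\end{definition}

The distinguished elements of $E^{\prime}$ need not include those of $E$. So
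the inclusion $M\subset M^{\prime}$ is not required to preserve degrees. In our
first extension it sends all of $M$ to degree zero.

\begin{lemma}
\label{ampl} Every frame of length $r$ has an extension of length $r+1$, with a
linear map $\tau:M\rightarrow M^{\prime}$, such that

\begin{itemize}
\item[(i)] the distinguished elements of $E^{\prime}$ form a basis of $D$;

\item[(ii)] $K$ is an ideal of $M^{\prime}$, and $\tau x-x\in K$ for all
$x\in M$;

\item[(iii)] if $x$ has degree $\alpha$ in $M$, then $\tau x$ has degree
$(\alpha,1)$ in $M^{\prime}$.
\end{itemize}
\end{lemma}

\begin{proof}
Identify $M$ with $M\otimes1$ in $M\otimes\mathbb{C}[\mathbb{Z}^{r+1}]$. Define
$\tau$ by
\[
\tau x=x\otimes t^{(\alpha,1)}\quad\text{for }x\text{ of degree }\alpha,
\]
and let $M^{\prime}$ be the Lie algebra generated by $M$ and $\tau M$. In other
words, $M^{\prime}$ is the graded ampliation of the smallest
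$\mathbb{Z}^{r+1}$-subgrading of $M$ in which each element of degree $\alpha$
lies in the two components with indices $0$ and $(\alpha,1)$.

The algebra $M^{\prime}$ is nilpotent and finitely generated, so it is finite
dimensional. It is spanned by elements $x\otimes t^{\beta}$, where $x$ is a
weight vector of some degree $\alpha$ and
\begin{equation}
\beta\geq0,\qquad(\beta_{1},\dots,\beta_{r})\leq\alpha. \label{rees}
\end{equation}
Indeed, $M$ and $\tau M$ are spanned by such elements, and the conditions are
preserved by taking brackets.

Let $H$ act on the first tensor factor. Let $D$ be a vector space with basis
$d_{1}^{\prime},\dots,d_{r+1}^{\prime}$, where $d_{i}^{\prime}$ acts on
$x\otimes t^{\beta}$ as multiplication by $\beta_{i}$. These actions are
commuting derivations of $M^{\prime}$. We take for $E^{\prime}$ the semidirect
product of $M^{\prime}$ and the commutative algebra $H^{\prime}=H\oplus D$,
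with the $d_{i}^{\prime}$ as distinguished elements. Condition (a) holds
because every weight of $H$ on $M^{\prime}$ is a weight of $H$ on $M$.
Condition (b) is the first inequality in (\ref{rees}). Clearly $[E,D]=0$.

The map $P(x\otimes t^{\beta})=x$ is a homomorphism of $M^{\prime}$ onto $M$
which fixes $M$ and commutes with $\ad H$. Its kernel $K$ is therefore an ideal
of $M^{\prime}$ with $[E,K]\subset K$. The second inequality in (\ref{rees})
shows that $PF_{k,m}(M^{\prime})\subset F_{k,m}(M)$ for $k\leq r$. Properties
(i)--(iii) hold by construction.
\end{proof}

The second extension realizes every rank one map from $M/I_{k}(M)$ to
$I_{k}(M)$ as a double bracket.

\begin{lemma}
\label{wreath} Let $E$ be a frame of length $r$, let $1\leq k\leq r$, and put
$I=I_{k}(M)$. Let $I^{\perp}$ be the annihilator of $I$ in $M^{\ast}$. There
are an extension $E^{\prime}$ with the same distinguished elements, an element
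$v\in M^{\prime}$, and a bilinear map
$h:I^{\perp}\times I\rightarrow M^{\prime}$ such that

\begin{itemize}
\item[(i)] $D=\mathbb{C}e$ for a non-zero element $e$, and $\ad e$ maps $K$
bijectively onto $K$;

\item[(ii)] $[h(\varphi,w),v]=0$ for all $\varphi\in I^{\perp}$ and $w\in I$;

\item[(iii)] the operator $U(\varphi,w)=(\ad h(\varphi,w))(\ad v)$ on
$E^{\prime}$ commutes with $\ad e$, leaves $K$ invariant, vanishes on
$H^{\prime}$, and satisfies
\[
U(\varphi,w)x=\varphi(x)w\quad\text{for all }x\in M.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $V$ be the quotient of the universal enveloping algebra of $M/I$ by a power
of its augmentation ideal. It is finite dimensional. Since $M/I$ is nilpotent,
the natural map $M/I\rightarrow V$ is injective if the power is high enough
(Birkhoff's theorem \cite{Bir}), and we fix such a power. Let $M$ act on $V$ by
left multiplication, and let $H$ act by the derivations induced by $\ad H$.
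Then $V$ is an $E$-module on which $M$ acts by nilpotent operators, $H$ acts
diagonally, and $I$ acts as zero. Also $H\cdot1=0$.

Let $A=\bigoplus_{i\geq0}A_{i}$ be the algebra of polynomial functions on $V$,
with its usual grading, so that $A_{1}=V^{\ast}$. We use three kinds of
derivations of $A$, determined by their values at $\lambda\in V^{\ast}$:
\[
\partial_{\xi}\lambda=\lambda(\xi),\qquad
(\theta(x)\lambda)(\xi)=-\lambda(x\cdot\xi),\qquad e\lambda=\lambda,
\]
where $\xi\in V$ and $x\in E$. Then $\theta$ is a representation of $E$,
$\theta(I)=0$, and
\[
\lbrack\theta(x),\partial_{\xi}]=\partial_{x\cdot\xi},\qquad
[e,\theta(x)]=0,\qquad[e,\partial_{\xi}]=-\partial_{\xi}.
\]
We work in the Lie algebra $(E\otimes A)\rtimes\operatorname{Der}A$, in which
\[
\lbrack x\otimes f,y\otimes g]=[x,y]\otimes fg,\qquad
[\delta,x\otimes f]=x\otimes\delta f.
\]
Identify $E$ with its image under the injective homomorphism
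$x\mapsto x\otimes1+\theta(x)$. An element $z\in I$ is then identified with
$z\otimes1$. Put $I^{[1]}=I$ and $I^{[i+1]}=[I,I^{[i]}]$. These are ideals of
$E$, and they vanish for large $i$. Define
\[
N_{-1}=\{\partial_{\xi}:\xi\in V\},\qquad N_{0}=M,\qquad
N_{i}=I^{[i]}\otimes A_{i}\quad(i\geq1),
\]
and $N_{i}=0$ for $i<-1$. Set
\[
M^{\prime}=\bigoplus_{i}N_{i},\qquad K=\bigoplus_{i\neq0}N_{i},\qquad
H^{\prime}=H\oplus\mathbb{C}e.
\]

\begin{claim}
$M^{\prime}$ is a nilpotent ideal of the finite dimensional Lie algebra
$E^{\prime}=M^{\prime}\oplus H^{\prime}$.
\end{claim}

Each $N_{i}$ is invariant under $\ad E$, and $\ad e$ acts on it as
multiplication by $i$. The inclusion $[N_{i},N_{j}]\subset N_{i+j}$ for
$i,j\geq1$ follows from $[I^{[i]},I^{[j]}]\subset I^{[i+j]}$. Further,
$[N_{-1},N_{-1}]=0$ and
\[
\lbrack N_{-1},N_{i}]\subset I^{[i]}\otimes A_{i-1}\subset N_{i-1}
\quad(i\geq1),
\]
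where for $i=1$ we use $I\otimes1=I\subset M$. Thus $M^{\prime}$ is a
$\mathbb{Z}$-graded Lie algebra, and is an ideal of $E^{\prime}$.

If $x\in N_{i}$ and $i\neq0$, then $\ad x$ is nilpotent on $M^{\prime}$ because
it shifts the grading. If $x\in M$, then $\ad x$ is nilpotent on $N_{-1}$ and
on $N_{0}$, and on $I^{[i]}\otimes A_{i}$ it is a sum of two commuting
nilpotent operators. Hence $\bigcup_{i}\ad N_{i}$ is a set of nilpotent
operators on $M^{\prime}$ closed under commutators. By Jacobson's theorem
\cite[Theorem 2.2.1]{Jac}, its span consists of nilpotent operators (compare
\cite[Corollary 7.4]{KST}). So $M^{\prime}$ is nilpotent by Engel's theorem.

\begin{claim}
$E^{\prime}$ is a frame and an extension of $E$.
\end{claim}

The commutative algebra $H^{\prime}$ acts diagonally on each $N_{i}$. An
element of $M^{\prime}$ commuting with $e$ lies in $M$, so (a) holds. The
degrees occurring in $V$ are sums, possibly empty, of degrees occurring in
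$M/I$. They are therefore non-negative, and their first $k$ coordinates vanish.
The first $k$ coordinates also vanish for all degrees occurring in $A$. It
follows that, for each degree occurring in $I^{[i]}\otimes A_{i}$, the first
$k$ coordinates form a positive vector. This proves (b). Finally,
$[E,K]\subset K$ and $[E,e]=0$, and the projection onto $M$ preserves degrees.

Property (i) is clear. Since $M/I$ embeds in $V$ and its image does not contain
$1$, we can choose $\lambda_{\varphi}\in V^{\ast}$, depending linearly on
$\varphi\in I^{\perp}$, with
\[
\lambda_{\varphi}(1)=0,\qquad\lambda_{\varphi}(x\cdot1)=\varphi(x)\quad
(x\in M).
\]
Put $v=\partial_{1}\in N_{-1}$ and
$h=h(\varphi,w)=w\otimes\lambda_{\varphi}\in N_{1}$. Then
$[v,h]=\lambda_{\varphi}(1)w=0$, which is (ii). The operator $U=(\ad h)(\ad v)$
preserves the eigenspaces of $\ad e$, so it commutes with $\ad e$ and leaves
$K$ invariant. We have $Ue=[h,v]=0$. For $x\in E$,
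\[
Ux=[h,-\partial_{x\cdot1}]=\lambda_{\varphi}(x\cdot1)w.
\]
This is $\varphi(x)w$ if $x\in M$, and zero if $x\in H$.
\end{proof}

\section{\label{srep}The Representation on $\ell^{1}$}

Fix a sequence of integers $k(j)$, with $1\leq k(j)\leq j$, which takes every
positive integer value infinitely often. We define frames
$E_{n}=M_{n}\oplus H_{n}$ inductively. The frame $E_{0}$, of length zero, is
the two-dimensional non-commutative Lie algebra, with $M_{0}=[E_{0},E_{0}]$ and
any complement $H_{0}$. For $j\geq1$ we take two steps.

\begin{itemize}
\item $E_{2j-1}$ is obtained from $E_{2j-2}$ by Lemma \ref{ampl}. We denote its
distinguished elements by $d_{j,1},\dots,d_{j,j}$, and the map $\tau$ by
$\tau_{j}$.

\item $E_{2j}$ is obtained from $E_{2j-1}$ by Lemma \ref{wreath} with $k=k(j)$.
We denote the objects given there by $e_{j}$, $v_{j}$, $h_{j}$ and $U_{j}$.
\end{itemize}

Both of these frames have length $j$. Write $M_{n}=M_{n-1}\oplus K_{n}$ and
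$H_{n}=H_{n-1}\oplus D_{n}$, and let
\[
M_{\infty}=\bigcup_{n}M_{n},\qquad
E_{\infty}=\bigcup_{n}E_{n}=M_{0}\oplus H_{0}\oplus
\bigoplus_{n\geq1}(K_{n}\oplus D_{n}).
\]
Let $P_{n}$ be the projection of $E_{\infty}$ onto $E_{n}$ along the later
summands. It maps $M_{\infty}$ onto $M_{n}$ and commutes with $\ad E_{n}$. By
the definition of an extension,
\begin{equation}
P_{n}F_{k,m}(M_{n^{\prime}})\subset F_{k,m}(M_{n})\quad\text{for }
n^{\prime}\geq n\geq2k-1. \label{pf}
\end{equation}

By an \textit{$\ell^{1}$-norm} we mean the sum of the moduli of the coordinates
in some basis. We are going to choose such a norm $|\cdot|$ on each of $M_{0}$,
$H_{0}$, $K_{n}$ and $D_{n}$, and to give $E_{\infty}$ the sum of these norms.
The norm of an operator is then the supremum of its norms on the summands. We
also write $|\varphi|$ for the dual norm of a functional.

For $x\in M_{n}$, let $\Vert x\Vert_{n}$ be the operator norm of $\ad x$ on
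$E_{n}$. By condition (a), this is a norm on $M_{n}$.

\begin{lemma}
\label{norms} The norms, and a decreasing sequence of numbers
$0<\eta_{n}\leq2^{-n}$, can be chosen so that the following conditions hold for
all $n\geq1$.

\begin{itemize}
\item[(i)] For $x\in M_{n-1}$, the norm of $\ad x$ on $K_{n}$ is at most
$\eta_{n}\Vert x\Vert_{n-1}$.

\item[(ii)] If $n=2j-1$, then
$|\sum_{k}c_{k}d_{j,k}|=\sum_{k}2^{k}|c_{k}|$. For $x\in M_{n-1}$, both
$|\tau_{j}x-x|$ and the norm of $\ad(\tau_{j}x-x)$ on $E_{n-1}\oplus K_{n}$ are
at most $2^{-j}|x|$.

\item[(iii)] If $n=2j$, then for all $(\varphi,w)$ in the domain of $h_{j}$ and
all $z\in K_{n}$,
\[
|U_{j}(\varphi,w)z|\leq|\varphi||w||z|,\qquad
\Vert U_{j}(\varphi,w)z\Vert_{n}\leq|\varphi||w|\,\Vert z\Vert_{n},
\]
and
\[
\eta_{n+1}\Vert h_{j}(\varphi,w)\Vert_{n}\Vert v_{j}\Vert_{n}\leq|\varphi||w|.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathcal{A}_{n}$ be the set of restrictions to $K_{n}$ of those operators
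in the non-unital associative algebra generated by $(\ad M_{n})|M_{n}$ which
leave $K_{n}$ invariant.

\begin{claim}
\label{small} Given a bounded subset of $\mathcal{A}_{n}$ and $\eta>0$, there
is an $\ell^{1}$-norm on $K_{n}$ in which all operators of the subset have norm
at most $\eta$.
\end{claim}

Since $M_{n}$ is nilpotent, $\mathcal{A}_{n}$ is a nilpotent algebra. So it is
strictly upper triangular in some basis $(b_{i})$ of $K_{n}$. It suffices to
put $|\sum c_{i}b_{i}|=\sum R^{i}|c_{i}|$ with $R$ large.

Choose any norms on $M_{0}$ and $H_{0}$, and let $\eta_{1}=1/2$. Suppose that
the norm on $E_{n-1}$ and the number $\eta_{n}$ have been chosen. The operators
$(\ad x)|K_{n}$, for $x\in M_{n-1}$ and $\Vert x\Vert_{n-1}\leq1$, form a
bounded subset $\mathcal{G}$ of $\mathcal{A}_{n}$.

Let $n=2j-1$. As $K_{n}$ is an ideal of $M_{n}$, we can apply Claim
\ref{small}, with $\eta=\eta_{n}\leq2^{-j}$, to $\mathcal{G}$ together with the
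operators $(\ad(\tau_{j}x-x))|K_{n}$ for $|x|\leq1$. Next multiply the norm on
$K_{n}$ by a small positive constant. This does not change the norms of
operators on $K_{n}$. On the other hand, $\tau_{j}x-x$ lies in $K_{n}$, and
$\ad(\tau_{j}x-x)$ maps $E_{n-1}$ into $K_{n}$. So a sufficiently small
constant gives the remaining estimates in (ii). The norm on $D_{n}$ is the one
prescribed in (ii). Put $\eta_{n+1}=\eta_{n}/2$.

Let $n=2j$. Apply Claim \ref{small}, with $\eta=\eta_{n}$, to $\mathcal{G}$
together with the operators $U_{j}(\varphi,w)|K_{n}$ for $|\varphi|,|w|\leq1$.
This gives (i) and, by bilinearity, the first estimate in (iii). The norm on
$M_{n}\oplus H_{n-1}$ is now fixed. For $z\in K_{n}$, the operator $\ad z$ maps
this space into $M_{n}$. Since $\ad e_{j}$ is injective on $K_{n}$, the norm of
this map is at most $C|[e_{j},z]|$, with a constant $C>0$ independent of $z$.
Put $|e_{j}|=1/C$. Then
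\[
\Vert z\Vert_{n}=C|[e_{j},z]|\quad\text{for all }z\in K_{n}.
\]
As $U_{j}(\varphi,w)$ commutes with $\ad e_{j}$, the second estimate in (iii)
follows from the first. Finally, $h_{j}$ is a bilinear map on finite
dimensional spaces, so the last estimate holds if we choose
$\eta_{n+1}\leq\eta_{n}/2$ small enough.
\end{proof}

Fix such norms, and let $\X$ be the completion of $E_{\infty}$. It is isometric
to $\ell^{1}$, and the $P_{n}$ extend to contractive projections on $\X$.

Let $x\in M_{n}$. The operator $\ad x$ leaves $E_{n}$ invariant. For $m>n$ it
leaves $K_{m}$ invariant and vanishes on $D_{m}$. Lemma \ref{norms}(i) shows
inductively that $\Vert x\Vert_{m}=\Vert x\Vert_{n}$ for $m\geq n$. Hence
$\ad x$ extends to an operator $\pi(x)$ on $\X$, and
\begin{equation}
\Vert\pi(x)\Vert=\Vert x\Vert_{n},\qquad\pi(x)P_{n}=P_{n}\pi(x),\qquad
\Vert\pi(x)(1-P_{n})\Vert\leq\eta_{n+1}\Vert\pi(x)\Vert. \label{block}
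\end{equation}
Thus $\pi$ is a faithful representation of $M_{\infty}$. We write
$\Vert x\Vert$ for $\Vert\pi(x)\Vert$, and define
\[
L=\overline{\pi(M_{\infty})}\subset\mathcal{B}(\X).
\]

\begin{lemma}
\label{volterra} $L$ is an infinite dimensional closed Volterra Lie algebra.
There are linear maps $Q_{n}:L\rightarrow M_{n}$ such that, for every $a\in L$,
\begin{equation}
P_{n}aP_{n}=\pi(Q_{n}a)P_{n},\qquad P_{n}Q_{m}a=Q_{n}a\ \ (m\geq n),\qquad
\pi(Q_{n}a)\rightarrow a\text{ in norm}. \label{qn}
\end{equation}
\end{lemma}

\begin{proof}
For $x\in M_{n}$, the operator $\ad x$ maps $E_{n}$ into $M_{n}$ and is
nilpotent on $M_{n}$. So $\pi(x)P_{n}$ is a nilpotent finite rank operator.
Letting $n\rightarrow\infty$ in (\ref{block}), we see that $\pi(x)$, and hence
every element of $L$, is a norm limit of such operators. Therefore $L$ is
Volterra. It is infinite dimensional because $K_{n}\neq0$ for odd $n$.

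For $x\in M_{\infty}$ and $\xi\in E_{n}$ we have $P_{n}[x,\xi]=[P_{n}x,\xi]$,
since $P_{n}$ commutes with $\ad\xi$. In other words,
\[
P_{n}\pi(x)P_{n}=\pi(P_{n}x)P_{n}.
\]
By (\ref{block}), $\Vert P_{n}x\Vert\leq\Vert x\Vert$. So the map
$\pi(x)\mapsto P_{n}x$ extends to a contraction $Q_{n}$ from $L$ to
$(M_{n},\Vert\cdot\Vert)$. The relations (\ref{qn}) hold on $\pi(M_{\infty})$,
and pass to its closure because the $Q_{n}$ are uniformly bounded.
\end{proof}

\section{\label{ssimple}The Simplicity Theorem}

We need three facts about the ideals $I_{k}(M_{n})$. The first says that, for
fixed $k$, they do not give rise to a non-zero ideal of $L$.

\begin{lemma}
\label{escape} Let $a\in L$ and $k\geq1$. If $Q_{n}a\in I_{k}(M_{n})$ for all
$n\geq2k-1$, then $a=0$.
\end{lemma}

\begin{proof}
We show that the elements $Q_{n}a$ can be pushed down the filtration
indefinitely.

\begin{claim}
\label{push} Let $1\leq l\leq k$ and $m\geq1$. If $Q_{n}a\in F_{l,m}(M_{n})$
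for all $n\geq2k-1$, then $Q_{n}a\in F_{l,m+1}(M_{n})$ for all $n\geq2k-1$.
\end{claim}

For $j\geq k$, put
\[
\xi_{j}=[d_{j,l},Q_{2j-1}a]=-P_{2j-1}\,a\,d_{j,l},
\]
where on the right the operator $a$ is applied to the vector $d_{j,l}\in\X$.
This vector has norm $2^{l}$ and is annihilated by $\pi(M_{2j-2})$. Therefore
\[
|\xi_{j}|\leq2^{l}\Vert a-\pi(Q_{2j-2}a)\Vert\rightarrow0\quad\text{as }
j\rightarrow\infty.
\]
By (\ref{filt}), $\xi_{j}-mQ_{2j-1}a\in F_{l,m+1}(M_{2j-1})$. Fix $n\geq2k-1$.
For $2j-1\geq n$, it follows from (\ref{pf}) and (\ref{qn}) that
\[
P_{n}\xi_{j}-mQ_{n}a\in F_{l,m+1}(M_{n}).
\]
Letting $j\rightarrow\infty$ and dividing by $m$, we obtain the claim.

By Claim \ref{push} and the second relation in (\ref{filt}), if
$Q_{n}a\in I_{l}(M_{n})$ for all $n\geq2k-1$, then the same is true with $l-1$
in place of $l$. After $k$ steps we find that $Q_{n}a=0$ for all $n\geq2k-1$.
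Hence $a=0$ by (\ref{qn}).
\end{proof}

The second fact is that these ideals nevertheless come close to any given
element, uniformly in $n$, when $k$ is large. Its proof depends on the choice
of $\ell^{1}$ as the underlying space.

\begin{lemma}
\label{near} Let $k\geq2$ and $y\in M_{2k-4}$. For every $j\geq k$ there is
$y_{j}\in I_{k}(M_{2j-1})$ such that
\[
|y_{j}|\leq3|y|\quad\text{and}\quad\Vert y_{j}-y\Vert\leq9\cdot2^{-k}|y|.
\]
\end{lemma}

\begin{proof}
We may assume that $|y|=1$. Put $y_{k-1}=y$ and $y_{j}=\tau_{j}y_{j-1}$ for
$j\geq k$. Since $y$ commutes with $D_{2k-3}$, it has degree zero in
$M_{2k-2}$. The frames $E_{2j-1}$ and $E_{2j}$ have the same distinguished
elements. So, by Lemma \ref{ampl}(iii), the degree of $y_{j}$ in $M_{2j-1}$ is
\[
(\underbrace{0,\dots,0}_{k-1},1,\dots,1)\in\mathbb{Z}^{j}.
\]
In particular, $y_{j}\in I_{k}(M_{2j-1})$. By Lemma \ref{norms}(ii),
$|y_{j}|\leq\prod_{i\geq1}(1+2^{-i})<3$.

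For $i\geq k$, let $z_{i}=y_{i}-y_{i-1}$. We estimate $\pi(z_{i})$ on the
summands of $\X$. On $E_{2i-2}\oplus K_{2i-1}$ its norm is at most
$3\cdot2^{-i}$, by Lemma \ref{norms}(ii). Since $y_{i-1}$ commutes with
$D_{2i-1}$, we have
\[
\lbrack z_{i},d_{i,l}]=
\begin{cases}
0 & \text{if }l<k,\\
-y_{i} & \text{if }k\leq l\leq i.
\end{cases}
\]
As $|d_{i,l}|=2^{l}$, the norm of $\pi(z_{i})$ on $D_{2i-1}$ is at most
$3\cdot2^{-k}$. Hence $\Vert z_{i}\Vert\leq3\cdot2^{-k}<1$, and by
(\ref{block}) the norm of $\pi(z_{i})$ on the later summands is at most
$\eta_{2i}\leq2^{-i}$.

Thus $\pi(z_{i})$ has norm at most $3\cdot2^{-i}$ on every summand other than
$D_{2i-1}$. A given summand equals $D_{2i-1}$ for at most one $i$. Therefore
the norm of $\pi(y_{j}-y)=\sum_{i=k}^{j}\pi(z_{i})$ on each summand, and hence
on $\X$, is at most
\[
3\cdot2^{-k}+\sum_{i\geq k}3\cdot2^{-i}=9\cdot2^{-k}.\qedhere
\]
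\end{proof}

The third fact is that the double brackets of Lemma \ref{wreath} remain under
control on all of $L$.

\begin{lemma}
\label{rankone} Let $n=2j$, let $(\varphi,w)$ be in the domain of $h_{j}$, and
put $h=\pi(h_{j}(\varphi,w))$ and $v=\pi(v_{j})$. Then, for every $a\in L$,
\[
\Vert\lbrack h,[v,a]]-\varphi(Q_{n-1}a)\pi(w)\Vert\leq|\varphi||w|
\big(\Vert Q_{n}a-Q_{n-1}a\Vert+6\Vert a-\pi(Q_{n}a)\Vert\big).
\]
\end{lemma}

\begin{proof}
Put $U=U_{j}(\varphi,w)$, $z=Q_{n}a-Q_{n-1}a$ and $b=a-\pi(Q_{n}a)$. By
(\ref{qn}), $z\in K_{n}$ and $P_{n}bP_{n}=0$. Lemma \ref{wreath}(iii) gives
\[
\lbrack h,[v,a]]=\varphi(Q_{n-1}a)\pi(w)+\pi(Uz)+[h,[v,b]].
\]
By Lemma \ref{norms}(iii), $\Vert Uz\Vert\leq|\varphi||w|\,\Vert z\Vert$. It
remains to estimate
\[
\lbrack h,[v,b]]=hvb+bvh-hbv-vbh.
\]

By Lemma \ref{wreath}(ii), $hv=vh$. On $E_{n}=M_{n-1}\oplus K_{n}\oplus H_{n}$
this operator equals $U$, which has norm at most $|\varphi||w|$ on the first
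two summands and vanishes on the third. On $(1-P_{n})\X$ its norm is at most
$\eta_{n+1}\Vert h\Vert\Vert v\Vert\leq|\varphi||w|$, by (\ref{block}) and
Lemma \ref{norms}(iii). Hence $\Vert hv\Vert\leq|\varphi||w|$.

Since $P_{n}bP_{n}=0$, we have
\[
hbv=h(1-P_{n})bv+hP_{n}b(1-P_{n})v,
\]
whence, by (\ref{block}),
\[
\Vert hbv\Vert\leq2\eta_{n+1}\Vert h\Vert\Vert v\Vert\Vert b\Vert\leq
2|\varphi||w|\,\Vert b\Vert.
\]
The same bound holds for $vbh$. Altogether
$\Vert[h,[v,b]]\Vert\leq6|\varphi||w|\,\Vert b\Vert$.
\end{proof}

We now come to the main result of this part.

\begin{theorem}
\label{main2} There is a topologically simple closed Lie algebra of Volterra
operators on $\ell^{1}$.
\end{theorem}

\begin{proof}
By Lemma \ref{volterra}, it suffices to show that a closed ideal $J$ of $L$
containing a non-zero element $a$ equals $L$. Let $y\in M_{\infty}$, and take
any $k\geq2$ with $y\in M_{2k-4}$. Let $y_{j}$ be the elements given by Lemma
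\ref{near}.

By Lemma \ref{escape}, there is $m\geq2k-1$ with $Q_{m}a\notin I_{k}(M_{m})$.
Choose a functional $\psi$ on $M_{m}$ which vanishes on $I_{k}(M_{m})$ and
satisfies $\psi(Q_{m}a)=1$.

There are infinitely many $j$ with $k(j)=k$ and $2j-1\geq m$. For each of them,
let $\varphi_{j}$ be the functional $\psi\circ P_{m}$ on $M_{2j-1}$. By
(\ref{pf}), it vanishes on $I_{k}(M_{2j-1})$, so $(\varphi_{j},y_{j})$ is in
the domain of $h_{j}$. Moreover,
\[
\varphi_{j}(Q_{2j-1}a)=1\quad\text{and}\quad
|\varphi_{j}||y_{j}|\leq3|\psi||y|.
\]
The operators
\[
a_{j}=[\pi(h_{j}(\varphi_{j},y_{j})),[\pi(v_{j}),a]]
\]
belong to $J$. By Lemma \ref{rankone} and (\ref{qn}),
$\Vert a_{j}-\pi(y_{j})\Vert\rightarrow0$ as $j\rightarrow\infty$ through these
values. Lemma \ref{near} now gives
\[
\operatorname{dist}(\pi(y),J)\leq9\cdot2^{-k}|y|.
\]
Since $k$ can be taken arbitrarily large, $\pi(y)\in J$. Thus $J$ contains
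$\pi(M_{\infty})$, and $J=L$.
\end{proof}

\section{\label{scons}Consequences}

\begin{corollary}
\label{compl} If a Banach space has a complemented subspace isomorphic to
$\ell^{1}$ or to $c_{0}$, then it carries a topologically simple closed Lie
algebra of Volterra operators. In particular, this is true of $c_{0}$, $C[0,1]$
and $L^{1}[0,1]$.
\end{corollary}

\begin{proof}
Every element $a$ of the algebra $L$ constructed above is a norm limit of
operators $\pi(x)P_{n}$, $x\in M_{n}$, whose matrices in the standard basis of
$\ell^{1}$ have finitely many non-zero entries. So $a$ is the adjoint of a
Volterra operator $a_{\ast}$ on $c_{0}$. The map $a\mapsto-a_{\ast}$ is an
isometric Lie homomorphism, and its image is an example on $c_{0}$. An example
on a complemented subspace gives one on the whole space, if its operators are
extended by zero on a complement.
\end{proof}

\begin{corollary}
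\label{uncond} For a Banach space $\X$ with an unconditional basis the
following conditions are equivalent.

\begin{enumerate}
\item Every closed Volterra Lie algebra on $\X$ of dimension greater than one
has a nontrivial closed ideal.

\item $\X$ is reflexive.
\end{enumerate}
\end{corollary}

\begin{proof}
Corollary \ref{reflexive} gives $(2)\Longrightarrow(1)$. By a theorem of James
(see \cite[Section 3.3]{AK}), a non-reflexive space with an unconditional basis
has a complemented subspace isomorphic to $\ell^{1}$ or to $c_{0}$. So
$(1)\Longrightarrow(2)$ follows from Corollary \ref{compl}.
\end{proof}

Finally, Corollary \ref{reflexive} gives information about Lie algebras of
compact operators that are not assumed to be quasinilpotent.

\begin{corollary}
\label{finrank} Let $L$ be a topologically simple closed Lie algebra of compact
operators on a reflexive space. Then the finite rank operators in $L$ are dense
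in $L$.
\end{corollary}

\begin{proof}
These operators form an ideal, so otherwise $L$ contains no non-zero finite
rank operator. For a closed Lie algebra of compact operators with this
property, every $\ad a$ is quasinilpotent, and consequently $[L,L]$ is Volterra
(see \cite[Theorems 2.4 and 2.5]{KST}, which rest on \cite{Woj, ShT2005}). But
$[L,L]$ is a non-zero ideal, so it is dense. Hence $L$ is Volterra, contrary to
Corollary \ref{reflexive}.
\end{proof}

\end{document}
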